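\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{\bf Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}^3}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\AD}{\mathcal{A}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Minimal surfaces with reflection symmetry]{The uniqueness problem for minimal surfaces with reflection symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The uniqueness problem for closed embedded minimal surfaces in $\s$ asks how far such a surface is determined by its genus and its symmetries. In genus greater than one, the known answers concern Lawson's surfaces. We prove that each of the nine surfaces found by Karcher, Pinkall and Sterling in 1988 is the only embedded minimal surface with its genus and its reflection group. More generally, every Coxeter tetrahedron in $\s$ contains exactly three minimal quadrilaterals that generate closed embedded surfaces by reflection, one for each way of pairing its faces. As an application, we show that exactly eight embedded minimal surfaces of genus $g>1$ have more than $24(g-1)$ symmetries.
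\end{abstract}

\maketitle

\section{Introduction}

The uniqueness problem for closed embedded minimal surfaces in the round sphere $\s\subset\R^4$ asks which of them are determined by their topology, or by their topology and a group of symmetries. In genus $0$ and $1$ no symmetry is needed: the surface is a great sphere by Almgren \cite{Almgren}, or the Clifford torus by Brendle \cite{Brendle}. In higher genus topology alone does not suffice, as Lawson's surfaces $\xi_{m,k}$ of genus $mk$ already show \cite{Lawson}.

The next examples came in 1988, when Karcher, Pinkall and Sterling \cite{KPS} built nine surfaces, of genus $3$, $5$, $6$, $7$, $11$, $17$, $19$, $73$ and $601$. We call them the \emph{KPS surfaces}. Each is generated by reflecting a minimal quadrilateral in the faces of a tetrahedron that tiles $\s$. In $\R^3$, Smyth \cite{Smyth} had shown that a tetrahedron contains three such quadrilaterals. His construction uses the scaling of $\R^3$. In $\s$ one has to solve a period problem instead, and the construction in \cite{KPS} does not count its solutions.

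Since then, both uniqueness and existence have been studied under symmetry assumptions.
\begin{itemize}
\item Kapouleas and Wiygul \cite{KaW} proved that $\xi_{m,k}$ is determined by its genus and its full symmetry group. Kusner, L\"u and Wang \cite{KLW} showed that certain subgroups of index $2$ suffice. In both papers the symmetries force the surface to contain great circles, and the problem becomes a Plateau problem. Espinar and P\'erez \cite{EP} characterized $\xi_{2,1}$ by a dihedral symmetry.
\vspace{2mm}
\item Surfaces with the genus and symmetries of KPS surfaces also arise from equivariant min-max theory \cite{Ketover} and from eigenvalue optimization \cite{KKMS}. Other highly symmetric surfaces were constructed in \cite{BWW}. Bobenko, Heller and Schmitt \cite{BHS1,BHS2} numerically found quadrilateral surfaces missing from \cite{KPS}, including one of genus $29$. Without a uniqueness theorem it is hard to tell when two constructions give the same surface.
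\end{itemize}
To our knowledge, uniqueness has not been established for any KPS surface. This leads to the question:
\begin{center}
\emph{Is a KPS surface determined by its genus and its reflection group, and which minimal quadrilaterals does a Coxeter tetrahedron in $\s$ contain?}
\end{center}

We answer both parts. A finite group $G<O(4)$ generated by reflections has \emph{rank $4$} if it fixes no nonzero vector. Its fundamental domain in $\s$ is then a tetrahedron $T$. Table \ref{tab} lists these groups. Let $g_G$ be the largest genus in the row of $G$.

\begin{table}[ht]
\begin{tabular}{llrl}
$G$ & diagram labels & $|G|$ & genera\\ \hline
$I_2(p)\times I_2(q)$, $p,q\geq2$ & $(p,2,q)$ & $4pq$ & $1,\ (p-1)(q-1),\ (p-1)(q-1)$\\
$A_3\times A_1$ & $(3,3,2)$ & $48$ & $\mathbf{3},\ \mathbf{3},\ 5$\\
$B_3\times A_1$ & $(4,3,2)$ & $96$ & $\mathbf{5},\ \mathbf{7},\ 11$\\
$H_3\times A_1$ & $(5,3,2)$ & $240$ & $\mathbf{11},\ \mathbf{19},\ 29$\\
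$A_4$ & $(3,3,3)$ & $120$ & $\mathbf{6},\ 11,\ 16$\\
$B_4$ & $(4,3,3)$ & $384$ & $\mathbf{17},\ 41,\ 57$\\
$D_4$ & branched & $192$ & $17,\ 17,\ 17$\\
$F_4$ & $(3,4,3)$ & $1152$ & $\mathbf{73},\ 97,\ 169$\\
$H_4$ & $(5,3,3)$ & $14400$ & $\mathbf{601},\ 1681,\ 2281$
\end{tabular}
\vspace{2mm}
\caption{The reflection groups of rank $4$. The KPS surfaces are in bold.}\label{tab}
\end{table}

\begin{theorem}\label{th}
Let $G<O(4)$ be a reflection group of rank $4$. There are exactly three $G$-symmetric closed embedded minimal surfaces in $\s$ of genus $1\leq g\leq g_G$. Each meets $T$ in a quadrilateral, and there is one for each of the three ways of pairing the faces of $T$, with paired faces carrying opposite sides. Their genera are listed in Table \ref{tab}, and two of them with the same genus are congruent.

In particular, a closed embedded minimal surface that has the genus of a KPS surface and is symmetric under a conjugate of its reflection group is congruent to that KPS surface.
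\end{theorem}

The first row shows that $\xi_{m,k}$, too, is determined by its genus and its reflections alone. This case was raised in \cite[Remark 4.6]{KaW} and \cite[Section 4]{KLW}, and for $k=1$ it is recorded as open in \cite{KS}. The existence part of Theorem \ref{th} overlaps with the constructions cited above; we give one proof for all rows.

Theorem \ref{th} also identifies the most symmetric minimal surfaces. The possible large group actions were studied topologically in \cite{WWZZ}; what we add is the geometric rigidity.

\begin{theorem}\label{th-max}
A closed embedded minimal surface in $\s$ of genus $g>1$ has more than $24(g-1)$ symmetries in $O(4)$ if and only if it is congruent to one of
\[\xi_{2,1},\ \xi_{3,1},\ \xi_{4,1},\ \xi_{2,2},\ \xi_{3,3},\ \xi_{4,4},\ \text{the KPS surfaces of genus $6$ and $73$}.\]
The number of symmetries is at most $48(g-1)$, with equality exactly for $\xi_{2,1}$, $\xi_{2,2}$ and the KPS surface of genus $6$.
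\end{theorem}

We start from the key idea of \cite{KLW}: the Euler number of the quotient orbifold dictates how the surface crosses the singular set, and this leaves a single disk in a tile. In \cite{KLW} the disk is a Plateau solution. Ours has a free boundary and is unstable, and the instability is what makes it unique. Let $\Lambda(t)$ be the least energy of a map into $T$ from a rectangle of modulus $t$, with sides going to the prescribed faces. A minimal quadrilateral realizes $\Lambda$ at its own modulus, and its parallel surfaces show that this modulus is a strict local maximum of $\Lambda$. Between two such maxima there would be a local minimum. That minimum would again come from a minimal quadrilateral, which is absurd.

Several ingredients have well-known sources. Comparing maps by means of first eigenfunctions goes back to Li and Yau \cite{LY} and Montiel and Ros \cite{MR}, and $\Lambda$ is a dual form of the equivariant eigenvalue problem in \cite{KKMS}. Area comparison for parallel surfaces was used by Ros \cite{Ros}. The relation between the second variations of area and energy \cite{EM,KS} is the infinitesimal counterpart of Proposition \ref{prop-max}. Our embeddedness proof is a nodal argument in the tradition of Rad\'o.

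\vspace{4mm}
\noindent
\textbf{Plan of the paper.}
Section 2 describes the groups and the Riemann surfaces on which they act. Section 3 shows that a surface of genus at most $g_G$ projects to a quadrilateral. Section 4 proves uniqueness. Section 5 proves existence and embeddedness, completing the proof of Theorem \ref{th}. Section 6 contains the proof of Theorem \ref{th-max} and an application to the first eigenvalue.

\section{On the symmetries of the KPS surfaces}

In this section we fix notation for a reflection group $G$ of rank $4$ and build the model surfaces $\Sigma_t$. The standard facts on reflection groups that we use are in \cite{Humphreys}.

\subsection{The tetrahedron $T=\s/G$}
A closed chamber of $G$ is a cone
\[C=\{v\in\R^4:\la v,n_i\ra\geq0,\ i=1,\dots,4\},\qquad \la n_i,n_j\ra=-\cos\frac{\pi}{m_{ij}}\leq0\quad(i\neq j),\]
where the $n_i$ are unit vectors and the $m_{ij}\geq2$ are integers. Set $T=C\cap\s$, let $F_i=T\cap n_i^\perp$ be its faces, and let $r_i$ be the reflection in $n_i^\perp$. Every $G$-orbit in $\s$ meets $T$ once, and the stabilizer of a point of $T$ is generated by the $r_i$ that fix it. The cone $C$ is spanned by the basis $\omega_i$ dual to $n_i$, and
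\begin{equation}\label{eq-acute}
\la\omega_i,\omega_j\ra\geq0\qquad\text{for all }i,j.
\end{equation}
We write $\R^4=\bigoplus_\alpha V_\alpha$ for the orthogonal decomposition into irreducible summands, and $v^\alpha$ for the components of $v$. Each pair $n_i,\omega_i$ lies in one summand, and $C$ is the product of the cones $C_\alpha=C\cap V_\alpha$.

\subsection{Projection onto the chamber}
For $v\in\R^4$ let $v_+$ be the nearest point of $C$, and put $v_-=v_+-v$. This is Moreau's decomposition \cite{Moreau}. It will play the role of the positive and negative parts of a function.

\begin{lemma}\label{lem-proj}\
\begin{enumerate}
\item We have $v_-=\sum c_jn_j$ with $c_j\geq0$ and $c_j\la v_+,n_j\ra=0$. If $v\in V_\alpha$, then $v_\pm\in V_\alpha$.
\item If $\la v,n_i\ra=0$, then $\la v_\pm,n_i\ra=0$.
\item If $f$ is an $\R^4$-valued $W^{1,2}$ map, then so are $f_\pm$, and almost everywhere
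\[|f|^2=|f_+|^2+|f_-|^2,\qquad |df|^2=|df_+|^2+|df_-|^2.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the Lagrange multiplier condition for the nearest point, together with the product structure of $C$. If $\la v,n_i\ra=0$, then
\[0\leq\la v_+,n_i\ra=\sum_j c_j\la n_j,n_i\ra\leq c_i.\]
Since $c_i\la v_+,n_i\ra=0$, this gives (2). Finally, $v\mapsto v_+$ is Lipschitz, and on each of finitely many polyhedral cones covering $\R^4$ it agrees with a linear orthogonal projection $\Pi$. Almost everywhere on the preimage of such a cone we have $df_+=\Pi\,df$, which gives (3).
\end{proof}

\subsection{The Riemann surfaces $\Sigma_t$}
Choose a pairing of the faces, and number them so that the pairs are $\{F_1,F_3\}$ and $\{F_2,F_4\}$. Let $P=[0,1]^2$, with coordinates $(y_1,y_2)$, interior $P^\circ$, and closed sides
\[S_1=\{y_1=0\},\quad S_2=\{y_2=0\},\quad S_3=\{y_1=1\},\quad S_4=\{y_2=1\}.\]
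Glue copies $\gamma P$, $\gamma\in G$, by attaching $\gamma P$ to $\gamma r_iP$ along $S_i$. This gives a closed connected surface $\Sigma$ on which $G$ acts with quotient $P$. We orient $\gamma P$ by the sign of $\det\gamma$.

For $t>0$ the coordinate $z=X+iY=ty_1+iy_2$ identifies $P$ with the rectangle $[0,t]\times[0,1]$ and makes $\Sigma$ a Riemann surface $\Sigma_t$. At a corner $z_0$ of order $m=m_{ij}$, where $2m$ tiles meet, a holomorphic coordinate $\zeta$ is given by $z-z_0=\zeta^{m/2}$. The quadratic differential $dz^2$ extends holomorphically to $\Sigma_t$. It vanishes to order $m-2$ at such a corner, and nowhere else.

\begin{lemma}\label{lem-quad}
A holomorphic quadratic differential on $\Sigma_t$ whose real part is $G$-invariant equals $c\,dz^2$ with $c\in\R$.
\end{lemma}

\begin{proof}
At a corner of order $m$, invariance under $\zeta\mapsto e^{2\pi i/m}\zeta$ allows only the terms $\zeta^j d\zeta^2$ with $j\equiv-2\pmod m$. So the quotient by $dz^2$ is holomorphic on $\Sigma_t$, hence constant. Invariance under a reflection makes the constant real.
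\end{proof}

\begin{example}\label{ex}
Counting vertices, edges and tiles shows that $\Sigma$ has genus
\begin{equation}\label{eq-genus}
g=1+\frac{|G|}{4}\Big(2-\frac1{m_{12}}-\frac1{m_{23}}-\frac1{m_{34}}-\frac1{m_{41}}\Big).
\end{equation}
For a linear Coxeter diagram with labels $(a,b,c)$, the three pairings have corner orders $(2,2,2,b)$, $(a,2,c,2)$ and $(a,b,c,2)$. For $D_4$ all three have corner orders $(3,3,2,2)$. This gives Table \ref{tab}. Equal entries in a row come from pairings exchanged by a symmetry of the diagram, that is, by an isometry of $T$ normalizing $G$. The Lawson surface $\xi_{p-1,q-1}$ is symmetric under $I_2(p)\times I_2(q)$, and the groups and genera of the KPS surfaces are those of \cite[Table 1]{KPS}.
\end{example}

\section{Embedded $G$-symmetric surfaces projected to $\s/G$}

In this section $M\subset\s$ is a closed embedded minimal surface of genus $g\geq1$. By Frankel's theorem \cite{Frankel}, any two closed minimal surfaces in $\s$ intersect. So $M$ is connected and meets every great sphere.

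\begin{theorem}\label{thm-quad}
If $M$ is $G$-symmetric and $g\leq g_G$, then $M\cap T$ is a quadrilateral with one side on each face of $T$. Moreover, for the corresponding pairing and some $t>0$, the surface $M$ is the image of a $G$-equivariant conformal embedding $x:\Sigma_t\to\s$ with $x(P)=M\cap T$.
\end{theorem}

We first describe the quotient for a reflection group of any rank.

\begin{lemma}\label{lem-orb}
Suppose $M$ is symmetric under a finite reflection group $G$ with chamber $C$. Then $M$ meets every mirror orthogonally. The quotient $N=M\cap C\cong M/G$ is a connected surface with corners that meets every wall of $C$. A corner between the walls $i$ and $j$ has angle $\pi/m_{ij}$, and
\begin{equation}\label{eq-orb}
\delta:=\frac{2(g-1)}{|G|}=-\chi(N)+\frac12\sum_{\text{\rm corners}}\Big(1-\frac1{m_{ij}}\Big).
\end{equation}
\end{lemma}

\begin{proof}
At a point of a mirror, the tangent plane of $M$ is invariant under the reflection. If it were tangent to the mirror, $M$ would locally be the graph of a function equal to its own negative, and so $M$ would be the mirror. Hence the tangent plane contains the normal of the mirror. It follows that $M$ crosses the intersection of two walls orthogonally and avoids the intersection of three. This gives the corner structure, and $N$ is connected because $M$ is.

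If $N$ missed a wall, its orbit under the reflections in the other walls would be a proper open and closed subset of $M$. Formula \eqref{eq-orb} is the multiplicativity of the orbifold Euler number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-quad}]
By Table \ref{tab}, the hypothesis $g\leq g_G$ gives
\[\delta\leq\tfrac12-\tfrac1{2p}-\tfrac1{2q}\ \text{ in the first row},\qquad \delta<\tfrac14\ \text{ in the next three},\qquad \delta<\tfrac13\ \text{ in the last five}.\]
Each corner contributes at least $\frac14$ to \eqref{eq-orb}. If $\chi(N)<0$, then $\delta\geq1$. If $N$ is an annulus, its two boundary curves visit four faces, so there are at least three corners and $\delta\geq\frac34$. Thus $N$ is a disk. It has at least four sides, and six or more would give $\delta\geq\frac12$.

Suppose $N$ is a pentagon. Its sides lie on faces $i,j,i,k,l$ in cyclic order, with $i,j,k,l$ distinct, so
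\[\delta=\frac32-\frac12\Big(\frac2{m_{ij}}+\frac1{m_{ik}}+\frac1{m_{kl}}+\frac1{m_{il}}\Big)\geq\frac14.\]
In the last five rows the diagram is connected. Then one of $m_{ij},m_{ik},m_{il}$ is at least $3$, and $\delta\geq\frac13$. In the first row we may assume that $r_i\in I_2(p)$. Then $\delta=1-\frac1p-\frac1{2q}$ if $r_j\in I_2(p)$, and $\delta=\frac12-\frac1{2p}$ otherwise. Each case contradicts the bounds above, so $N$ is a quadrilateral.

Finally, $N$ is conformally equivalent to a rectangle $[0,t]\times[0,1]$, with corners corresponding. By Schwarz reflection and removal of the singularities at the corners, this equivalence extends to an equivariant conformal diffeomorphism $\Sigma_t\to M$.
\end{proof}

\section{Uniqueness of embedded symmetric minimal surfaces}

In this section and the next, $G$ has rank $4$ and the pairing $\{F_1,F_3\},\{F_2,F_4\}$ is fixed.

\begin{theorem}\label{thm-unique}
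At most one $G$-symmetric closed embedded minimal surface meets $T$ in a quadrilateral with this pairing.
\end{theorem}

We work with the spaces
\[\HH=\{f\in W^{1,2}(P,\R^4):\la f,n_i\ra=0\text{ on }S_i,\ i=1,\dots,4\},\qquad \AD=\{u\in\HH:u\in T\text{ a.e.}\}.\]
Points have zero capacity, so the elements of $\HH$ are the restrictions to $P$ of the $G$-equivariant $W^{1,2}$ maps on $\Sigma_t$, and we identify the two. By Lemma \ref{lem-proj}, $f\in\HH$ implies $f_\pm\in\HH$; here $f_\pm$ are formed on $P$ and then extended equivariantly.

Norms, integrals and the Laplacian on $\Sigma_t$ refer to any smooth $G$-invariant conformal metric. The Dirichlet integral over one tile is
\[E_t(f)=\int_P|df|^2=\frac{A(f)}t+tB(f),\]
where $A(f)=\int_P|\partial_1f|^2\,dy_1dy_2$ and $B(f)=\int_P|\partial_2f|^2\,dy_1dy_2$. Define
\[\Lambda(t)=\inf_{u\in\AD}E_t(u).\]
Let $u$ depend only on $y_1$ and run along the edge $F_2\cap F_4$ from $F_1$ to $F_3$. Then $u\in\AD$ and $B(u)=0$. Together with the same construction on $F_1\cap F_3$, this gives
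\begin{equation}\label{eq-ends}
\Lambda(t)\to0\qquad\text{as }t\to0\text{ or }t\to\infty.
\end{equation}
Since $E_{t'}\leq\max(t/t',t'/t)E_t$, the function $\Lambda$ is continuous.

\subsection{Ground states}
The first lemma is a Perron--Frobenius theorem for the cone $C$.

\begin{lemma}\label{lem-PF}
Let $\rho\geq0$ be a smooth $G$-invariant function on $\Sigma_t$ that is not identically zero. Let $\lambda_\alpha$ be the infimum of $E_t(f)/\int_P\rho|f|^2$ over $V_\alpha$-valued $f\in\HH$.
\begin{enumerate}
\item The infimum is attained exactly by the nonzero multiples of one smooth map $e_\alpha$. This map solves $-\Delta e_\alpha=\lambda_\alpha\rho\,e_\alpha$ and sends $P^\circ$ into the interior of $C_\alpha$.
\item If $u\in\AD$ is smooth, $-\Delta u=\rho u$, and $u^\alpha\not\equiv0$, then $\lambda_\alpha=1$ and $u^\alpha$ is a positive multiple of $e_\alpha$.
\end{enumerate}
\end{lemma}

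\begin{proof}
Equivariant maps have mean zero on $\Sigma_t$, because $G$ fixes no nonzero vector. So the infimum is positive and attained. Averaging test maps over $G$ shows that a minimizer $f$ solves $-\Delta f=\lambda_\alpha\rho f$ on all of $\Sigma_t$, and hence is smooth.

The form $E_t(f)-\lambda_\alpha\int_P\rho|f|^2$ is nonnegative, and by Lemma \ref{lem-proj} its value at $f$ is the sum of its values at $f_+$ and $f_-$. It therefore vanishes at $f_+$, so $f_+$ solves the same equation. By Lemma \ref{lem-proj}(1), only $v=0$ satisfies $v_+=(-v)_+=0$. Replacing $f$ by $-f$ if necessary, we may assume $f_+\not\equiv0$.

For $n_i\in V_\alpha$, the function $\la f_+,n_i\ra$ is nonnegative and superharmonic on $P^\circ$, so it is positive there or identically zero. In the second case it vanishes on $\Sigma_t$ by unique continuation. Then $f_+\perp Gn_i$ by equivariance, and $f_+\equiv0$ by irreducibility of $V_\alpha$. Hence $f_+$ maps $P^\circ$ into the interior of $C_\alpha$. By Lemma \ref{lem-proj}(1), $f_-=0$ on $P^\circ$, so $f=f_+$.

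Thus the linear functional $f\mapsto\la f(p),n_i\ra$, for fixed $p\in P^\circ$, vanishes on no nonzero element of the eigenspace. The eigenspace is therefore a line, which proves (1).

In (2), the maximum principle shows that $u^\alpha\neq0$ everywhere on $P^\circ$. So $\la u^\alpha,e_\alpha\ra>0$ there, by \eqref{eq-acute}. Green's formula on $\Sigma_t$ gives $(\lambda_\alpha-1)\int\rho\la u^\alpha,e_\alpha\ra=0$, and (2) follows.
\end{proof}

We call $u\in\AD$ a \emph{minimizer at $t$} if $E_t(u)=\Lambda(t)$.

\begin{lemma}\label{lem-min}\
\begin{enumerate}
\item For each $t$ there is a minimizer. Every minimizer $u$ is a smooth nonconstant harmonic map $\Sigma_t\to\s$, and with $\rho=|du|^2$ it satisfies
\begin{equation}\label{eq-poinc}
E_t(f)\geq\int_P\rho|f|^2\qquad\text{for all }f\in\HH.
\end{equation}
\item Every $v\in\HH$ with $|v|=1$ satisfies $E_t(v)\geq\Lambda(t)$.
\item All minimizers at $t$ have the same energy density $\rho$, and their components are nonnegative multiples of the corresponding maps $e_\alpha$.
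\item A smooth harmonic map $u\in\AD$ with $u^\alpha\not\equiv0$ for all $\alpha$ is a minimizer.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\AD$ is weakly closed, so a minimizer $u$ exists. It is nonconstant because the four faces have no common point.

Let $\varphi\in\HH$ be bounded, and put $w=u+\varepsilon\varphi$ for small $\varepsilon\in\R$. Then $|w_-|=\operatorname{dist}(w,C)\leq|\varepsilon\varphi|$, so $|w_+|^2\geq1+2\varepsilon\la u,\varphi\ra$. The map $w_+/|w_+|$ belongs to $\AD$, and its derivative has norm at most $|dw|/|w_+|$. Therefore
\[E_t(u)\leq\int_P\frac{|du+\varepsilon\,d\varphi|^2}{1+2\varepsilon\la u,\varphi\ra},\]
with equality at $\varepsilon=0$. Differentiating gives $\int_P\la du,d\varphi\ra=\int_P|du|^2\la u,\varphi\ra$. By averaging over $G$, the map $u$ is weakly harmonic on $\Sigma_t$. Weakly harmonic maps from a surface to a sphere are smooth, by H\'elein's theorem \cite{Helein}.

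To prove \eqref{eq-poinc} we need $\lambda_\alpha\geq1$ for every $\alpha$. If $u^\alpha\not\equiv0$, this is Lemma \ref{lem-PF}(2). If $u^\alpha\equiv0$, we compare $u$ with $(u+\varepsilon e_\alpha)/|u+\varepsilon e_\alpha|\in\AD$ for $\varepsilon>0$, and get
\[E_t(u)\leq\int_P\frac{|du|^2+\varepsilon^2|de_\alpha|^2}{1+\varepsilon^2|e_\alpha|^2}=E_t(u)+\varepsilon^2(\lambda_\alpha-1)\int_P\rho|e_\alpha|^2+O(\varepsilon^4).\]
This proves (1).

If $|v|=1$, then \eqref{eq-poinc} reads $E_t(v)\geq\int_P\rho=E_t(u)$, which is (2). If $v$ is another minimizer, equality holds. Each nonzero $v^\alpha$ is then a positive multiple of $e_\alpha$, with $\lambda_\alpha=1$. So $-\Delta v=\rho v$ and $|dv|^2=\rho$, which is (3). Under the hypothesis of (4), Lemma \ref{lem-PF}(2) gives \eqref{eq-poinc} directly, and $u$ minimizes by the argument for (2).
\end{proof}

\subsection{Conformal minimizers}
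The Hopf differential $\la u_z,u_z\ra dz^2$ of a minimizer is holomorphic. By Lemma \ref{lem-quad}, $\la u_X,u_Y\ra=0$ and $|u_X|^2-|u_Y|^2$ is constant. Integrating over $P$, we find that
\begin{equation}\label{eq-conf}
\text{a minimizer $u$ at $t$ is weakly conformal}\iff A(u)=t^2B(u).
\end{equation}
We call such a map a \emph{conformal minimizer}. For a map $x$ we write $x_i=\la x,n_i\ra$.

\begin{lemma}\label{lem-imm}
A conformal minimizer $x$ is a minimal immersion of $\Sigma_t$ whose image lies in no great sphere, and $x_i>0$ on $P\setminus S_i$. Its unit normal $\nu$ is $G$-equivariant, and its second fundamental form is $c\,(dX^2-dY^2)$ for a constant $c\neq0$.
\end{lemma}

\begin{proof}
The map $x$ is a branched minimal immersion. In a holomorphic coordinate $\zeta$ centered at a branch point, $x_\zeta=\zeta^jh$ with $j\geq1$ and $h$ smooth and nonvanishing. So $\nu$ extends smoothly across branch points, and the holomorphic differential $Q=\la x_{\zeta\zeta},\nu\ra d\zeta^2$ vanishes at them. Each $r_i$ reverses the orientations of both $\Sigma$ and $\R^4$, so $\nu$ is equivariant.

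By Lemma \ref{lem-quad}, $Q$ is a real multiple of $dz^2$. If $Q=0$, then $\nu$ is a constant vector fixed by $G$, which is impossible. So $c\neq0$, the image lies in no great sphere, and branch points can occur only at corners.

All components $x^\alpha$ are nonzero, so $x_i>0$ on $P^\circ$ by Lemma \ref{lem-PF}. A point of $P\setminus S_i$ has a neighborhood covered by tiles $\gamma P$ with $\gamma\in\la r_j:j\neq i\ra$. On these tiles $x_i\geq0$, so $x_i>0$ at the point by the maximum principle.

At a corner $S_i\cap S_j$, half of the surrounding tiles form a half-disk in the coordinate $\zeta$. The function $x_i$ is positive inside this half-disk and vanishes on its diameter. Hopf's lemma gives $dx_i\neq0$ at the corner, so $x$ is unbranched.
\end{proof}

\begin{proposition}\label{prop-max}
If there is a conformal minimizer at $t$, then $t$ is a strict local maximum of $\Lambda$.
\end{proposition}

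\begin{proof}
Let $x$ be a conformal minimizer at $t$. By Lemma \ref{lem-imm} we can choose the sign of $\nu$ so that $\nu_X=-\kappa x_X$ and $\nu_Y=\kappa x_Y$, where $\kappa$ is continuous on $P$ and positive away from the corners. For small $s$, the parallel maps
\[x^s=\cos s\;x+\sin s\;\nu\]
are equivariant immersions into $\s$. Their induced metrics are
\[h_s=|x_X|^2\,(a^2dX^2+b^2dY^2),\qquad a=\cos s-\kappa\sin s,\quad b=\cos s+\kappa\sin s.\]
Since $ab=\cos^2s-\kappa^2\sin^2s<1$ for $s\neq0$, we have $\area(P,h_s)<\area(P,h_0)$.

The quadrilateral $(P,h_s)$ is conformally equivalent to a rectangle $[0,\tau(s)]\times[0,1]$, with corresponding sides. Reparametrize $x^s$ by this rectangle. Lemma \ref{lem-min}(2) gives
\begin{equation}\label{eq-par}
\Lambda(\tau(s))\leq2\area(P,h_s)<2\area(P,h_0)=\Lambda(t)\qquad(s\neq0).
\end{equation}

It remains to show that the values $\tau(s)$ cover a neighborhood of $t=\tau(0)$. The number $\tau(s)$ is the least $h_s$-Dirichlet integral of a function equal to $0$ on $S_2$ and $1$ on $S_4$. Likewise $1/\tau(s)$ is the least such integral for $S_1$ and $S_3$. In particular $\tau$ is continuous. Testing with $Y$ and $X/t$ gives
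\[\tau(s)\leq\int_P\frac ab\,dX\,dY,\qquad\frac1{\tau(s)}\leq\frac1{t^2}\int_P\frac ba\,dX\,dY.\]
So $\tau(s)<t$ for $s>0$, and $\tau(s)>t$ for $s<0$. The proposition follows from \eqref{eq-par} and the intermediate value theorem.
\end{proof}

\begin{proposition}\label{prop-one}
There is at most one pair $(t,x)$ such that $x$ is a conformal minimizer at $t$.
\end{proposition}

\begin{proof}
Suppose there are conformal minimizers at $t_1<t_2$. By Proposition \ref{prop-max}, the minimum of $\Lambda$ on $[t_1,t_2]$ is attained at an interior point $t_*$. Let $u$ be a minimizer at $t_*$. For $t\in[t_1,t_2]$,
\[E_t(u)\geq\Lambda(t)\geq\Lambda(t_*)=E_{t_*}(u).\]
So the derivative of $t\mapsto E_t(u)$ vanishes at $t_*$, which means $A(u)=t_*^2B(u)$. By \eqref{eq-conf}, $u$ is a conformal minimizer. Then $t_*$ is a strict local maximum of $\Lambda$, contradicting its choice.

Now let $x$ and $\tilde x$ be conformal minimizers at the same $t$. By Lemma \ref{lem-min}(3), they induce the same metric, and $\tilde x^\alpha=a_\alpha x^\alpha$ with $a_\alpha>0$. By Lemma \ref{lem-imm} and the Gauss equation, their second fundamental forms agree up to sign. Bonnet's theorem gives $\tilde x=Ox$ with $O\in O(4)$. The image of $x$ spans $\R^4$, so $O$ acts on $V_\alpha$ as multiplication by $a_\alpha$. Hence every $a_\alpha=1$ and $\tilde x=x$.
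\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-unique}]
As at the end of Section 3, such a surface is the image of a conformal harmonic embedding $x\in\AD$ of some $\Sigma_t$. Its genus is positive by \eqref{eq-genus}, so it lies in no great sphere and no component $x^\alpha$ vanishes. By Lemma \ref{lem-min}(4), $x$ is a conformal minimizer. Now apply Proposition \ref{prop-one}.
\end{proof}

\section{Existence of embedded symmetric minimal surfaces}

We now show that the peak of $\Lambda$ produces a surface.

\begin{theorem}\label{thm-exist}
The function $\Lambda$ attains its maximum at a unique point $t_0$. There is a conformal minimizer $x$ at $t_0$, and $x:\Sigma_{t_0}\to\s$ is an embedding.
\end{theorem}

\begin{lemma}\label{lem-peak}
If $\Lambda$ attains its maximum at $t_0$, then there is a conformal minimizer at $t_0$.
\end{lemma}

\begin{proof}
Let $t_j\downarrow t_0$, and let $u_j$ be a minimizer at $t_j$. The inequalities
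\[E_{t_j}(u_j)\leq\Lambda(t_0)\leq E_{t_0}(u_j)\]
give $A(u_j)\geq t_jt_0B(u_j)$. By continuity of $\Lambda$, the $u_j$ form a minimizing sequence at $t_0$. A subsequence therefore converges strongly in $W^{1,2}$ to a minimizer $u$ with $A(u)\geq t_0^2B(u)$. Approaching $t_0$ from below gives a minimizer $v$ with $A(v)\leq t_0^2B(v)$.

By Lemma \ref{lem-min}(3), $u=\sum a_\alpha e_\alpha$ and $v=\sum b_\alpha e_\alpha$ with $a_\alpha,b_\alpha\geq0$. For $\theta\in[0,1]$ put
\[w_\theta=\sum_\alpha\big((1-\theta)a_\alpha^2+\theta b_\alpha^2\big)^{1/2}e_\alpha.\]
The summands $V_\alpha$ are orthogonal, so $|w_\theta|^2$, $A(w_\theta)$ and $B(w_\theta)$ are affine in $\theta$. Hence each $w_\theta$ lies in $\AD$ and is a minimizer at $t_0$. One of them satisfies \eqref{eq-conf}.
\end{proof}

For the rest of this section, $x$ is a conformal minimizer and $\Sigma$ carries the induced metric, so that $\rho=2$. By equivariance and Lemma \ref{lem-imm}, the outward unit conormal $\eta$ of $P$ satisfies $\partial_\eta x=-n_j$ along $S_j$.

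For $a\in\R^4$ let $\ell_a=\la a,x\ra$. A \emph{nodal domain} of $\ell_a$ is a component $D$ of $\{p\in P:\ell_a(p)\neq0\}$. We call $D$ \emph{anchored} if it contains an interior point of a side $S_j$ such that $\la a,n_j\ra$ is nonzero and has the sign opposite to that of $\ell_a$ on $D$.

\begin{lemma}\label{lem-nodal}
If $\ell_a$ changes sign on $P$, then each nodal domain is anchored or meets all four sides.
\end{lemma}

\begin{proof}
Suppose $D$ is not anchored and misses $S_i$. We may assume $\ell_a>0$ on $D$. Let $h$ equal $\ell_a$ on $D$ and $0$ on the rest of $P$. Since $\Delta\ell_a=-2\ell_a$, Green's formula gives
\[\int_P\big(|dh|^2-2h^2\big)=-\sum_j\la a,n_j\ra\int_{S_j}h\leq0.\]
On the other hand $h\omega_i\in\HH$, because $h=0$ on $S_i$ and $\omega_i\perp n_j$ for $j\neq i$. So equality holds in \eqref{eq-poinc} for $h\omega_i$, and this map is a nonzero multiple of some $e_\alpha$. Then $h>0$ on all of $P^\circ$, contrary to the change of sign.
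\end{proof}

\begin{lemma}\label{lem-sign}
For a suitable choice of $\nu$, the functions $\nu_i=\la\nu,n_i\ra$ satisfy $\nu_1,\nu_3>0$ and $\nu_2,\nu_4<0$ on $P^\circ$.
\end{lemma}

\begin{proof}
Fix $p\in P^\circ$ and take $a=\nu(p)$. Since $p$ is not umbilic, $\ell_a$ has a nondegenerate saddle at $p$ with value $0$. Let $D_1,\dots,D_4$ be the nodal domains containing the four sectors at $p$, in cyclic order. They are distinct. Otherwise a loop through $p$ would enclose a nodal domain disjoint from $\partial P$, contradicting Lemma \ref{lem-nodal}.

A path from $S_1$ to $S_3$ meets every path from $S_2$ to $S_4$. So at most one $D_k$ meets all four sides, and after renumbering we may assume that $D_2,D_3,D_4$ are anchored, at points $p_2,p_3,p_4$. Arcs from $p$ to $p_2$ in $D_2$ and to $p_4$ in $D_4$ form a crosscut of $P$ separating $D_1$ from $D_3$. Because of the signs, the side through $p_3$ contains neither $p_2$ nor $p_4$. It therefore lies on the same side of the crosscut as $D_3$, and $D_1$ misses it. Hence $D_1$ is anchored as well, at a point $p_1$.

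The points $p_1,\dots,p_4$ occur in cyclic order on $\partial P$, and the signs of $\la a,n_j\ra$ on the sides containing them alternate. So they lie on four different sides, and $\nu_1(p),\dots,\nu_4(p)$ are nonzero with alternating signs. The lemma follows since $P^\circ$ is connected.
\end{proof}

\begin{lemma}\label{lem-inj}
The map $x$ is injective on $P^\circ$.
\end{lemma}

\begin{proof}
The function $w=x_1/(x_1+x_3)$ equals $0$ on $S_1$, equals $1$ on $S_3$, and lies in $(0,1)$ elsewhere on $P$. Its level sets in $P\setminus(S_1\cup S_3)$ are the zero sets of $\ell_a$, where $a=n_1-\mu n_3$ and $\mu>0$. We first show that these are arcs.

At a critical point of $w$ in $P^\circ$, the corresponding vector $a$ would be a multiple of $\nu$. But $\la a,n_1\ra>0>\la a,n_3\ra$, contradicting Lemma \ref{lem-sign}.

Next suppose that the tangential derivative of $w$ vanishes at an interior point of $S_j$, where $j\in\{2,4\}$. Let a prime denote orthogonal projection onto $n_j^\perp$. Then $a'=n_1'-\mu n_3'$ is a multiple of $\nu$. Since
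\[\la n_1',n_3'\ra=\la n_1,n_3\ra-\la n_1,n_j\ra\la n_3,n_j\ra\leq0,\]
we again have $\la a',n_1\ra>0>\la a',n_3\ra$. This is impossible, because $\nu_1\nu_3\geq0$ on $P$.

Thus $w$ has no critical point in $P^\circ$ and is strictly monotone along $S_2$ and $S_4$. A closed level curve would enclose a critical point. So each of these level sets is a single arc from $S_2$ to $S_4$. Points with the same image under $x$ lie on the same arc, so it suffices to prove injectivity on the interior of one arc $\{\ell_a=0\}$.

Put $L=\operatorname{span}(\omega_2,\omega_4)=\{n_1,n_3\}^\perp$ and
\[v=\big(\mu-\la n_1,n_3\ra\big)n_1+\big(1-\mu\la n_1,n_3\ra\big)n_3.\]
Then $a^\perp=\R v\oplus L$, and $\la v,\nu\ra>0$ on $P^\circ$ by Lemma \ref{lem-sign}. Parametrize the arc regularly, and let $y$ be the orthogonal projection of $x$ to $L$. The vectors $x$ and $\dot x$ are independent and lie in $a^\perp$. If $y$ and $\dot y$ were dependent, then $v$ would lie in the span of $x$ and $\dot x$, giving $\la v,\nu\ra=0$. So the polar angle of $y$ in the plane $L$ is strictly monotone. Moreover $y$ stays in a half-plane, since $\la y,\omega_2\ra=\la x,\omega_2\ra>0$ by \eqref{eq-acute}. Hence $y$, and with it $x$, is injective on the interior of the arc.
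\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
The function $\Lambda$ is positive and continuous, so by \eqref{eq-ends} it attains its maximum. Lemma \ref{lem-peak} and Proposition \ref{prop-one} give the unique point $t_0$ and the conformal minimizer $x$. It is an immersion by Lemma \ref{lem-imm}.

Distinct open tiles map into distinct open chambers, and the boundaries of tiles map into mirrors. By Lemma \ref{lem-inj}, every double point of $x$ lies on a mirror. If $x(p)$ lies on the mirror of a reflection $r$, then $r$ fixes $p$, because $x_i>0$ on $P\setminus S_i$. So $r$ fixes $\nu(p)$, and every sheet of $x$ meets every mirror orthogonally.

Suppose two sheets pass through one point. They cannot coincide on an open set, since no open set of a sheet lies in the mirrors. Two distinct minimal sheets through a point cross transversally along some arc: if they are tangent at the point, this follows from the local structure of the nodal set of the difference of their graph functions. A subarc lies in one mirror. Along it, both tangent planes are spanned by the tangent of the arc and the normal of the mirror. This contradicts transversality, so $x$ is an embedding.
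\end{proof}

\begin{proof}[Proof of Theorem \ref{th}]
For each pairing, Theorem \ref{thm-exist} gives a $G$-symmetric embedded minimal surface that meets $T$ in the quadrilateral $x(P)$. Its genus is given by \eqref{eq-genus}. By Theorems \ref{thm-quad} and \ref{thm-unique}, there are no other surfaces of genus $1\leq g\leq g_G$. If two pairings give the same genus, they are exchanged by an isometry of $T$ (Example \ref{ex}). By uniqueness, this isometry carries one surface to the other.
\end{proof}

\section{Embedded minimal surfaces with maximal symmetry}

In this section we apply Theorem \ref{th} to surfaces for which no reflection symmetry is assumed in advance, and then to the first Laplace eigenvalue.

\begin{proof}[Proof of Theorem \ref{th-max}]
Let $\Gamma<O(4)$ be the symmetry group of $M$. It is finite and acts faithfully on $M$, since $g>1$. Suppose $|\Gamma|>24(g-1)$. Let $\Gamma^1$ be the subgroup preserving each side of $M$, and put $\Gamma^0=\Gamma^1\cap SO(4)$. Then $[\Gamma:\Gamma^0]\leq4$, so the oriented orbifold $M/\Gamma^0$ has Euler number in $(-\frac13,0)$.

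The Hopf differential of $M$ is nonzero and $\Gamma^0$-invariant. It descends to a quadratic differential with at most simple poles at the cone points, so $M/\Gamma^0$ is not a sphere with three cone points. The only remaining possibilities are spheres with cone orders $(2,2,2,n)$, where $n\in\{3,4,5\}$. Hence $|\Gamma^0|=\frac{4n}{n-2}(g-1)\leq12(g-1)$. It follows that $[\Gamma:\Gamma^0]=4$ and
\begin{equation}\label{eq-order}
|\Gamma|=\frac{16n}{n-2}(g-1)\leq48(g-1).
\end{equation}

The group $\Gamma^1/\Gamma^0$ acts on the sphere $M/\Gamma^0$ by an anticonformal involution. This involution fixes the cone point of order $n$, so it is the reflection in a circle. Thus $M/\Gamma^1$ is a disk, either with corners of orders $(2,2,2,n)$, or with corners of orders $(2,n)$ and one interior cone point of order $2$.

An element of $\Gamma^1\setminus\Gamma^0$ that fixes $p\in M$ also fixes $\nu(p)$ and reverses the orientation of $T_pM$. It is therefore a reflection of $\R^4$. Let $G$ be the group generated by all reflections in $\Gamma$. It is normal in $\Gamma$, and $G<\Gamma^1$ by Lemma \ref{lem-orb}. It contains the stabilizer in $\Gamma^1$ of every point lying over the boundary of the disk. So $M/G\to M/\Gamma^1$ is a covering that is branched only over the interior cone point, if there is one. The local degree there is $2$, because $M/G$ has no interior cone points.

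Hence $M/G$ is a quadrilateral with corner orders $(2,2,2,n)$ or $(2,n,2,n)$ in cyclic order. Two opposite sides on the same wall would force a pattern $(m,m,m',m')$. So the four sides lie on four different walls, and $G$ has rank $4$. Number the faces of $T$ as in Section 2.

The quadrilateral crosses four edges of $T$ once each, and separates the remaining edges $F_1\cap F_3$ and $F_2\cap F_4$. Some element of $\Gamma$ exchanges the two sides of $M$. After composing with an element of $G$, we may assume that it preserves $T$. It then exchanges these two edges, so $m_{13}=m_{24}=:m$. There are two cases.
\begin{itemize}
\item If $m=2$, then $G$ is $I_2(n)\times I_2(2)$ or $I_2(n)\times I_2(n)$. By Theorem \ref{th}, $M$ is congruent to $\xi_{n-1,1}$ or $\xi_{n-1,n-1}$.
\item If $m\geq3$, the pattern $(2,n,2,n)$ would put a cycle in the Coxeter diagram. So the pattern is $(2,2,2,n)$, and the diagram is linear with labels $(m,n,m)$. Then $G$ is $A_4$ with $n=3$, or $F_4$ with $n=4$. By Theorem \ref{th}, $M$ is congruent to the KPS surface of genus $6$ or $73$.
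\end{itemize}

Conversely, by Theorem \ref{thm-unique}, every isometry of $T$ that preserves the pairing is a symmetry of the corresponding surface. In the eight cases above there are $2$ such isometries for the pattern $(2,2,2,n)$, and $4$ for $(2,n,2,n)$. By \eqref{eq-genus}, the surface has at least $\frac{16n}{n-2}(g-1)>24(g-1)$ symmetries. Equality with $48(g-1)$ in \eqref{eq-order} corresponds to $n=3$.
\end{proof}

Choe and Soret \cite{CS} proved that $\lambda_1=2$ for a closed embedded minimal surface in $\s$ that is symmetric under a reflection group with tetrahedral fundamental domain, provided the fundamental piece is simply connected and has fewer than six edges. Combined with Theorem \ref{thm-exist}, this identifies the maximizer of the equivariant eigenvalue problem of \cite{KKMS} for all the actions in Table \ref{tab}.

\begin{theorem}\label{th-eig}
Let $M$ be one of the surfaces in Theorem \ref{th}, and let $h$ be a smooth $G$-invariant Riemannian metric on $M$. Then
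\[\lambda_1(h)\area(h)\leq2\area(M).\]
Equality holds if and only if $h$ is a constant multiple of the induced metric, up to a diffeomorphism commuting with $G$.
\end{theorem}

\begin{proof}
The surface $(M,h)$ is equivariantly conformal to some $\Sigma_t$. A minimizer at $t$ is equivariant, so it has mean zero with respect to $h$. Using its coordinates as test functions gives
\[\lambda_1(h)\area(h)\leq|G|\Lambda(t)\leq|G|\Lambda(t_0)=2\area(M).\]
If equality holds, then $t=t_0$ and $-\Delta_hx=\lambda_1(h)x$ for the conformal minimizer $x$. So $|dx|_h^2$ is constant, and $h$ is a multiple of the induced metric. The induced metric attains equality by \cite{CS}.
\end{proof}

\begin{remark}\
\begin{enumerate}
\item Uniqueness also identifies surfaces in different rows of Table \ref{tab}. Since $A_3<B_3$ and $D_4<B_4$, the surface of genus $5$ for $A_3\times A_1$ and the surfaces of genus $17$ for $D_4$ are congruent to the KPS surfaces of those genera.
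\item The proof of Proposition \ref{prop-one} uses that a quadrilateral has only one conformal modulus. The pentagons of \cite{BHS2} have two, and their uniqueness is not settled here. Nor do we prove uniqueness under the rotation subgroup $G\cap SO(4)$, whose quotient orbifolds also have two moduli and for which Lemma \ref{lem-PF} has no evident substitute.
\end{enumerate}
\end{remark}

\end{document}
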